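\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\br}{\mathbf r}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
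\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Universality at all distances for left and right eigenvectors of non-Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a real or complex $N\times N$ matrix whose entries are i.i.d.\ with $4+\delta$ moments. We couple $A$ with a Ginibre matrix so that, in any $N^c$ microscopic discs centered in the closed unit disc, the two matrices have asymptotically the same eigenvalues, the same projections of left and right eigenvectors, and the same diagonal and off-diagonal overlaps. No separation between the eigenvalues is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}
The eigenvectors of a Wigner matrix behave like columns of a Haar matrix: finitely many deterministic projections of finitely many of them are asymptotically Gaussian and independent \cite{KY13,BY17,MY22}. The eigenvectors of a non-Hermitian i.i.d.\ matrix are not orthogonal, and already in the Gaussian (Ginibre) ensemble they are correlated with the eigenvalues and with each other \cite{CM98,BZ18,BD20}. The natural conjecture is that this whole joint law is universal.

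Local \emph{eigenvalue} statistics are known to be universal at the edge \cite{CESedge} and in the bulk \cite{MO,Oreal,DY}. For complex matrices in the bulk, $4+\delta$ moments suffice \cite{Osparse}. For eigenvectors, the following results assume that all moments are finite. Dubova, Yang, Yau and Yin \cite{DYYY} considered complex matrices and finitely many bulk eigenvalues at mutual distances at least $N^{-1/2+\epsilon}$, with one eigenvector, left or right, for each. They proved that finite rank projections of these vectors are asymptotically independent Gaussians. Osman found the law of the projections of a single bulk eigenvector of a real or complex matrix \cite{Ovec}. He also found the law of a single diagonal overlap, in the bulk and at the edge, for complex matrices and for real eigenvalues of real matrices \cite{Oover}. Cipolloni, Erd\H{o}s and Xu \cite{CEX} proved an optimal upper bound on the off-diagonal overlaps, and recorded their universality as an open conjecture.

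The bulk universality results above first treat matrices with a small Gaussian component by a partial Schur decomposition, and then remove this component by moment matching. A direct comparison with the Ginibre ensemble, as is done at the edge, meets an obstacle in the bulk: the term produced by the fourth moment is a priori of order one. We show that this term cancels. No Gaussian divisible ensemble is then needed, and the positions of the eigenvalues play no role.

Throughout, the entries of $\sqrt NA$ are independent with a common law $\nu$, which does not depend on $N$. For $x\sim\nu$ and some $\delta\in(0,1]$ we assume
\begin{equation}\label{eq:assumption}
\E x=0,\qquad \E|x|^2=1,\qquad \E|x|^{4+\delta}<\infty .
\end{equation}
Either $x$ is real (the \emph{real case}) or $\E x^2=0$ (the \emph{complex case}, with the normalization customary in the local laws on which \cite{DYYY} also relies). We write $\tilde A$ for the Ginibre matrix of the same class. For a simple eigenvalue $\lambda$ of $A$, let $u_\lambda,v_\lambda$ be unit vectors with $Au_\lambda=\lambda u_\lambda$ and $v_\lambda^*A=\lambda v_\lambda^*$.

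\begin{theorem}\label{thm:main}
There is $c=c(\delta)>0$ such that the following holds for every $R>0$ and all $N\ge N_0(R,\nu)$. Let $m,r\le N^c$, let $z_1,\dots,z_m$ be any points with $|z_j|\le1$, and let $Q\in\C^{N\times r}$ be deterministic with orthonormal columns. Put $\Omega=\bigcup_j\{|z-z_j|\le RN^{-1/2}\}$. Then $A$ and $\tilde A$ can be coupled so that the following event has probability at least $1-N^{-c}$.

There is a bijection $\lambda\mapsto\tilde\lambda$ from a set $\Lambda$ of simple eigenvalues of $A$ onto a set $\tilde\Lambda$ of simple eigenvalues of $\tilde A$, where each set contains all eigenvalues of its matrix in $\Omega$. Write $\tilde u_\lambda,\tilde v_\lambda$ for the unit eigenvectors of $\tilde A$ at $\tilde\lambda$. For a suitable choice of phases and all $\lambda,\mu\in\Lambda$,
\begin{align}
\sqrt N\big(|\lambda-\tilde\lambda|+\|Q^*(u_\lambda-\tilde u_\lambda)\|+\|Q^*(v_\lambda-\tilde v_\lambda)\|\big)&\le N^{-c},\label{eq:main1}\\
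\big(1+\sqrt N|\lambda-\mu|\big)\big(|u_\lambda^*u_\mu-\tilde u_\lambda^*\tilde u_\mu|+|v_\lambda^*v_\mu-\tilde v_\lambda^*\tilde v_\mu|\big)&\le N^{-c},\label{eq:main2}\\
\big|v_\lambda^*u_\lambda/\tilde v_\lambda^*\tilde u_\lambda-1\big|&\le N^{-c}.\label{eq:main3}
\end{align}
\end{theorem}

Let $P_\lambda=u_\lambda v_\lambda^*/v_\lambda^*u_\lambda$ be the spectral projection and $\mathcal O_{\lambda\mu}=\tr P_\lambda P_\mu^*$ the overlap. Theorem \ref{thm:main} and the bound \eqref{eq:angles} for $\tilde A$ give, with probability $1-O(N^{-c})$,
\[
|\mathcal O_{\lambda\mu}-\tilde{\mathcal O}_{\lambda\mu}|\le N^{-c/2}\,\frac{(\tilde{\mathcal O}_{\lambda\lambda}\tilde{\mathcal O}_{\mu\mu})^{1/2}}{1+N|\lambda-\mu|^2},\qquad\lambda,\mu\in\Lambda .
\]
The fraction is the natural size of the overlap \cite{BD20,CEX}. So the joint law of the overlaps is universal at every distance, which settles the conjecture mentioned in \cite{CEX} in the sense of distributions.

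For projections the limit is explicit. In the next two statements $m,r$ are fixed and $\nu$ has all moments. The test function $\theta(w;\cdot)$ is bounded, Lipschitz, compactly supported in $w\in\C^m$, and unchanged when any of its vector arguments is multiplied by a phase. Sums run over $m$-tuples $(\lambda_j)$ of distinct simple eigenvalues, with $w_j=\sqrt N(\lambda_j-z_j)$.

\begin{corollary}\label{cor:explicit}
Consider the complex case with arbitrary $|z_j|\le1$, and fix $0\le m_R\le m$. Let $y_j=u_{\lambda_j}$ for $j\le m_R$ and $y_j=v_{\lambda_j}$ for $j>m_R$. Given $w\in\C^m$, let $\mathsf S$ be the upper triangular $m\times m$ matrix with diagonal $s_j=\sqrt Nz_j+w_j$ and independent standard complex Gaussians above it. Let $x_j$ be its unit eigenvector at $s_j$, right for $j\le m_R$ and left for $j>m_R$. Let $\Gamma$ be an independent $r\times m$ standard complex Gaussian matrix. Then
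\[
\E\sum\theta\big(w;(\sqrt NQ^*y_j)_j\big)=\int_{\C^m}\E\,\theta\big(w;(\Gamma x_j)_j\big)\det[K_N(s_j,s_k)]_{j,k=1}^m\dd^{2m}w+O(N^{-c/2}),
\]
where $K_N(s,s')=\pi^{-1}e^{-(|s|^2+|s'|^2)/2}\sum_{k<N}(s\overline{s'})^k/k!$.
\end{corollary}

\begin{corollary}\label{cor:indep}
Let $|z_j|\le1$. In the complex case assume $\sqrt N|z_j-z_k|\to\infty$ for $j\ne k$. In the real case assume that the $2m$ points $z_j,\bar z_j$ are $N^{-1/2+\tau}$-separated for some $\tau>0$. Let $g_j,g_j'$ be standard complex Gaussian vectors in $\C^r$, independent of each other and of $A$. Then
\[
\E\sum\theta\big(w;(\sqrt NQ^*u_{\lambda_j},\sqrt NQ^*v_{\lambda_j})_j\big)-\E\sum\theta\big(w;(g_j,g_j')_j\big)\longrightarrow0 .
\]
\end{corollary}

Corollary \ref{cor:indep} extends the main theorem of \cite{DYYY} to the closed disc, to both eigenvectors of each eigenvalue, and to real matrices. In the complex case its separation condition is optimal. Indeed, for $m=m_R=2$ and $r=1$ in Corollary \ref{cor:explicit}, the covariance of $|\Gamma x_1|^2$ and $|\Gamma x_2|^2$ is $\E[|\mathsf S_{12}|^2/(|\mathsf S_{12}|^2+|s_1-s_2|^2)]$, which vanishes only as $|s_1-s_2|\to\infty$. We do not claim that the moment condition in \eqref{eq:assumption} is optimal. We also do not treat $0<|\E x^2|<1$, or expectations of the heavy-tailed variables $\mathcal O_{\lambda\mu}$.

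Section \ref{sec:obs} states a comparison theorem for functions of the Hermitized resolvent, and Sections \ref{sec:sym}--\ref{sec:contr} prove it. A few rows and columns of $A$ can be made Gaussian at a cost $N^{-1/2}$. The resulting symmetries remove the third moment term. They also turn the fourth moment term into three operators that only contract a row index with a column index; see \eqref{eq:key}. Such contractions are small because the low left and right singular vectors of $A-z$ are almost orthogonal. Section \ref{sec:main} recovers the spectral projections as contour integrals. Section \ref{sec:green} collects the quoted results and the a priori bounds.

Several ingredients are borrowed. Comparison through Girko's formula goes back to Tao and Vu \cite{TV15}. We use the interpolation of Knowles and Yin \cite{KY17}, as does \cite{DYYY}. Our treatment of the third moment is a form of the usual unmatched index argument. Loop equations are known to produce cancellations in Hermitian edge comparisons, see \cite{HY26}, and to characterize Hermitian local statistics \cite{BH26}. The triangular model in Corollary \ref{cor:explicit} is the classical Schur form of the Ginibre matrix \cite{CM98,BZ18,BD20}.

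\subsection{Notation}
We put $(\F,\beta,\mathcal U)=(\R,1,\{1\})$ in the real case and $(\C,2,\{1,i\})$ in the complex case. Singular values are $\sigma_1\le\sigma_2\le\cdots$, and $\Av$ is the average over distinct indices in $\{1,\dots,N\}$. An event has overwhelming probability if its probability is $1-O(N^{-D})$ for every $D$. We write $X\prec Y$ if, for every $\tau>0$, $|X|\le N^\tau Y$ with overwhelming probability. The constant $C$ in $N^{C\epsilon}$ does not depend on $\epsilon,R,\nu$. Constants in $O(\cdot)$ and $\lesssim$ may depend on these, but not on the points $z_j$ or on any vectors.

\section{Resolvent observables}\label{sec:obs}
The \emph{coordinate vectors} of $\C^N\oplus\C^N$ are $\be_a=(e_a,0)$ and $\bff_a=(0,e_a)$. Let $E_1,E_2$ project onto the two summands, and let $F=\sum_a\be_a\bff_a^*$. For $\zeta=(z,\eta)\in\C\times\R$ set
\[
\cH_z=\begin{pmatrix}0&A-z\\(A-z)^*&0\end{pmatrix},\quad G_\zeta=(\cH_z-i\eta)^{-1},\quad L_\zeta=\log\det\big[(A-z)^*(A-z)+\eta^2\big].
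\]
Fix $R$ and a small $\epsilon>0$. Given at most $N^\epsilon$ points $z_j$ in the closed unit disc, define
\[
\rho_j=(1-|z_j|^2)^{1/2}+N^{-1/4},\qquad\eta_j=(N\rho_j)^{-1},\qquad d_{jk}=|z_j-z_k|+N^{-1/2},
\]
and the windows
\[
\cW_j=\{(z,\eta):|z-z_j|\le RN^{-1/2},\ N^{-\epsilon}\eta_j\le|\eta|\le\eta_j\}.
\]
For $\zeta\in\cW_j$, $\zeta'\in\cW_k$ and $E\in\{E_1,E_2\}$ put
\[
T_{\zeta\zeta'}=\frac{d_{jk}}{\sqrt N\rho_j\rho_k}\,G_\zeta EG_{\zeta'} .
\]
The prefactor is at most $3$. Let $\cV$ consist of the coordinate vectors and at most $N^\epsilon$ further deterministic unit vectors. The \emph{basic quantities} are
\begin{equation}\label{eq:basic}
\bx^*G_\zeta\by,\qquad\rho_j^{-1}\bx^*(G_\zeta-G_{\zeta''})\by,\qquad\be^*T_{\zeta\zeta'}\be',
\end{equation}
where $\zeta,\zeta''\in\cW_j$, $\zeta'\in\cW_k$, $\bx,\by\in\cV$, and $\be,\be'$ are coordinate vectors. If $\nu$ has all moments, they are $\prec N^{4\epsilon}$ by Lemma \ref{lem:apriori}. Let $\cG=\cG(\epsilon)$ be the set of matrices whose basic quantities, with $R+1$ in place of $R$, all have modulus at most $2N^{5\epsilon}$.

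\begin{defn}
An observable is a function of $A$ of one of the forms
\[
\int L_\zeta\dd\mu(\zeta),\qquad\rho_j^{-1}\int\bx^*G_\zeta\by\dd\mu(\zeta),\qquad\int\be^*T_{\zeta\zeta'}\be'\dd\mu(\zeta,\zeta').
\]
Here $\mu$ is a deterministic complex measure of total variation $O(1)$. In the first two cases it lives on one $\cW_j$ and has total mass zero. In the third it lives on one $\cW_j\times\cW_k$. We call $\bx,\by,\be,\be'$ the test vectors.
\end{defn}

Since $G_{(z,\eta)}^*=G_{(z,-\eta)}$, the complex conjugate of an observable is an observable. Let $\mathbf Y=(Y_1,\dots,Y_n)$ consist of $n\le N^\epsilon$ observables. Let $\xi=N^{-0.51}\xi_0$, where $\xi_0$ is independent of the matrix and has a fixed smooth density supported in the unit disc. The shift $A\mapsto A-\xi$ preserves eigenvectors and moves eigenvalues by a negligible amount. Its randomness is used only in Section \ref{sec:contr}. Finally, set
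\[
\Phi(A)=f(\mathbf Y(A-\xi)),
\]
where $f:\C^n\to[0,1]$ is smooth and its partial derivatives of order $k$ are $O_k(N^{2k\epsilon})$.

\begin{theorem}\label{thm:comp}
Under \eqref{eq:assumption} we have $\pp(A\notin\cG)\lesssim N^{C\epsilon-\delta/2}$ and
\[
|\E\Phi(A)-\E\Phi(\tilde A)|\lesssim N^{C\epsilon}(N^{-\delta/2}+N^{-1/100}).
\]
\end{theorem}

\begin{corollary}\label{cor:couple}
If $\epsilon\le\epsilon_0(\delta)$, the pairs $(A,\xi)$ and $(\tilde A,\tilde\xi)$ can be coupled so that $\|\mathbf Y(A-\xi)-\mathbf Y(\tilde A-\tilde\xi)\|\le3N^{-\epsilon}$ with probability at least $1-3N^{-\epsilon}$.
\end{corollary}
\begin{proof}
Let $t=N^{-\epsilon}$, and let $S^t$ be the $t$-neighborhood of a Borel set $S\subset\C^n$. Convolve $\mathbf 1_{S^t}$ with a Gaussian of standard deviation $N^{-2\epsilon}$ in each coordinate. The result is an admissible $f$, and $\mathbf 1_S-N^{-1}\le f\le\mathbf 1_{S^{2t}}+N^{-1}$. By Theorem \ref{thm:comp}, the two laws of $\mathbf Y$ are at Prokhorov distance at most $2t$. Strassen's theorem couples them. We then sample $(A,\xi)$ and $(\tilde A,\tilde\xi)$ from their conditional laws.
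\end{proof}

For $B\in\F^{N\times N}$ let $\partial_B\Psi(A)=\frac{\mathrm d}{\mathrm dt}\Psi(A+tB)|_{t=0}$, with $t$ real. For $\omega\in\F$ with $|\omega|=1$, write $\partial_{ab}^\omega=\partial_{\omega e_ae_b^*}$. We call these \emph{entry derivatives}. Theorem \ref{thm:comp} rests on the next two estimates. In both, $\nu$ has all moments, and the constants depend on $\nu$ only through bounds on them.

\begin{prop}\label{prop:third}
Uniformly in $\omega$, we have $\Av_{a,b}|\E(\partial_{ab}^\omega)^3\Phi|\lesssim N^{C\epsilon-1}$.
\end{prop}

\begin{prop}\label{prop:fourth}
Uniformly in $\omega$, we have $|\Av_{a,b}\E(\partial_{ab}^\omega)^4\Phi|\lesssim N^{C\epsilon-1/100}$.
\end{prop}

\section{Cutoff and approximate symmetries}\label{sec:sym}
We also differentiate along row operations. Put $\cD_B\Psi(A)=\frac{\mathrm d}{\mathrm dt}\Psi(A+tBA)|_{t=0}$, $\cD_{ab}^\omega=\cD_{\omega e_ae_b^*}$ and $\cD_{ab}=\cD_{ab}^1$. With $\br_b=(0,A^*e_b)$,
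\[
\partial_{ab}^\omega\cH_z=\omega\be_a\bff_b^*+\bar\omega\bff_b\be_a^*,\qquad\cD_{ab}^\omega\cH_z=\omega\be_a\br_b^*+\bar\omega\br_b\be_a^* .
\]
A variation $V$ of $\cH_z$ produces the variations
\begin{equation}\label{eq:rules}
\dot L_\zeta=\tr G_\zeta V,\qquad\dot G_\zeta=-G_\zeta VG_\zeta,\qquad\dot T_{\zeta\zeta'}=-G_\zeta VT_{\zeta\zeta'}-T_{\zeta\zeta'}VG_{\zeta'} .
\end{equation}
The vectors $\br_b$ can be eliminated by the identity
\begin{equation}\label{eq:row}
G_\zeta\br_b=\be_b+i\eta G_\zeta\be_b+\bar zG_\zeta\bff_b
\end{equation}
and its adjoint. A \emph{derivative of $\Phi$} is a function obtained from $\Phi$ by applying a bounded number of operators $\partial_{ab}^\omega$ and $\cD_{ab}^\omega$.

\begin{lemma}\label{lem:cutoff}
\textup{(i)} Every derivative $\Psi$ of $\Phi$ is $O(N^{C\epsilon})$ on $\cG$ and $O(N^C)$ everywhere. This remains true if we add to each test vector $O(1)$ coordinate vectors with bounded coefficients. It also holds for the derivatives of $\Psi$ in these coefficients.

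\textup{(ii)} There is a smooth $\chi:\F^{N\times N}\to[0,1]$, supported in $\cG$, whose entry derivatives of order $k$ are $O(N^{C_k\epsilon})$. It equals $1$ wherever the quantities defining $\cG$ are all at most $N^{4.5\epsilon}$.
\end{lemma}
\begin{proof}
(i) Apply one or more operators to an observable of the first two types. By \eqref{eq:rules} and \eqref{eq:row}, the result is $\int\mathsf P\dd\mu$ or $\rho_j^{-1}\int\mathsf P\dd\mu$. Here $\mathsf P$ is a polynomial of bounded degree and with bounded coefficients in $z,\bar z,\eta$ and $O(1)$ entries $\bx^*G_\zeta\by$, with $\bx,\by\in\cV$. On $\cG$ each variable is $O(N^{5\epsilon})$ and oscillates by $O(N^{5\epsilon}\rho_j)$ over the window. As $\mu$ has mass zero, the result is $O(N^{C\epsilon})$. For the third type we get the integral of a polynomial in the parameters and in entries of $G_\zeta,G_{\zeta'},T_{\zeta\zeta'}$, with no large prefactor. The chain rule gives the bound on $\cG$, and $\|G_\zeta\|\le|\eta|^{-1}$ gives the global bound. The remaining claims hold because observables are sesquilinear in their test vectors.

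(ii) List as $Z_\alpha$ the quantities defining $\cG$, with parameters restricted to an $N^{-10}$-net. There are at most $N^{100}$ of them, and they determine the others up to $o(1)$. Put
\[
p=\lceil200/\epsilon\rceil,\qquad\Xi=\sum_\alpha|N^{-5\epsilon}Z_\alpha|^{2p},\qquad\chi=\chi_0(\Xi),
\]
where $\chi_0$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. On $\{\Xi\le1\}\subset\cG$, the entry derivatives of $Z_\alpha$ of order $k$ are $O(N^{C_k\epsilon})$, as in (i). On the same set, H\"older's inequality gives
\[
\sum_\alpha|N^{-5\epsilon}Z_\alpha|^{2p-l}\le N^{50l/p}\le N^{l\epsilon},\qquad l\le2p .
\]
Hence the entry derivatives of $\Xi$ are $O(N^{C_k\epsilon})$ there, and (ii) follows.
\end{proof}

Thus all entry derivatives of $\chi\Psi$ of bounded order are $O(N^{C\epsilon})$ \emph{everywhere}. If $\nu$ has all moments, then with overwhelming probability $\chi=1$ near $A$. The same holds near $UAU^*$ for any deterministic orthogonal or unitary $U$ acting on $O(1)$ coordinates, since the basic quantities of $UAU^*$ are bounded linear combinations of those of $A$. At these matrices we insert and remove $\chi$ in expectations without further comment.

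\begin{proof}[Proof of Theorem \ref{thm:comp}]
By the Richter--Tchakaloff theorem, some finitely supported law $\hat\nu$ on $\F$ has the same mixed moments as $\nu$ up to order four. Let $\hat A$ have entry law $\hat\nu$, and let $H$ be $\chi$ or $\chi\Phi$. As a function of one entry $N^{-1/2}x$, it differs from its Taylor polynomial of degree four at zero by
\[
O(N^{C\epsilon})\min\{|N^{-1/2}x|^4,|N^{-1/2}x|^5\}\lesssim N^{C\epsilon-2-\delta/2}|x|^{4+\delta}.
\]
Replacing the entries one at a time gives $|\E H(A)-\E H(\hat A)|\lesssim N^{C\epsilon-\delta/2}$. In particular $\E(1-\chi(A))\lesssim N^{C\epsilon-\delta/2}$. This proves the first claim. Since $0\le\Phi\le1$, it also reduces the second to a comparison of $\hat A$ with $\tilde A$.

Let $\nu_0$ be the Gaussian law, and let $A_t$ have entry law $t\hat\nu+(1-t)\nu_0$. Its moments are bounded uniformly in $t\in[0,1]$. Let $A_t^{ab}$ be $A_t$ with the entry $(a,b)$ set to zero. For $H=\chi\Phi$,
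\[
\frac{\mathrm d}{\mathrm dt}\E H(A_t)=\sum_{a,b}\int\E H(A_t^{ab}+N^{-1/2}xe_ae_b^*)\,(\hat\nu-\nu_0)(\mathrm dx).
\]
Expand to fourth order in $x$. The terms of order at most two cancel. Restoring the centered entry $(a,b)$ changes the expectation of each remaining derivative by $O(N^{C\epsilon-1})$. Up to an error $O(N^{C\epsilon-1/2})$, which includes the terms $a=b$, we are left with
\[
\sum_{k=3,4}\frac{N^{-k/2}}{k!}\sum_{a\ne b}\int|x|^k\,\E(\partial_{ab}^{x/|x|})^k\Phi(A_t)\,(\hat\nu-\nu_0)(\mathrm dx).
\]
This is $O(N^{C\epsilon-1/100})$ by Propositions \ref{prop:third} and \ref{prop:fourth}.
\end{proof}

From here to the end of Section \ref{sec:contr}, $\nu$ has all moments. Define
\[
q_a=N^{-1/2}+\max_{\bx}\big(|\be_a^*\bx|+|\bff_a^*\bx|\big),\qquad\cL_{ab}=\frac1{\beta N}\sum_{l=1}^N\sum_{\omega\in\mathcal U}\partial_{al}^\omega\partial_{bl}^\omega ,
\]
where the maximum is over the at most $2N^\epsilon$ test vectors of $\mathbf Y$. Then $\Av_aq_a\lesssim N^{\epsilon-1/2}$ and $\cL_{ab}=\cL_{ba}$.

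\begin{lemma}\label{lem:sym}
\textup{(i)} Let $I$ be a set of at most three indices. Let $U\in\F^{N\times N}$ be orthogonal or unitary and act only on these coordinates. Let $B_1,\dots,B_k$, with $k\le4$, be bounded and supported in $I\times I$. If each $B_i$ is replaced by $UB_iU^*$, then $\E\partial_{B_1}\cdots\partial_{B_k}\Phi$ and $\E\cD_{B_1}\cdots\cD_{B_k}\Phi$ change by $O(N^{C\epsilon}\sum_{a\in I}q_a)$.

\textup{(ii)} For every derivative $\Psi$ of $\Phi$ and all $a,b$, we have $\E\cD_{ab}\Psi=\E\cL_{ab}\Psi+O(N^{C\epsilon-1/2})$.
\end{lemma}
\begin{proof}
(i) Let $\Psi$ be the derivative formed with the $B_i$, and $\Psi^U$ the one formed with the $UB_iU^*$. Display the dependence on the test vectors and put $\mathbf U=U\oplus U$. Then
\begin{equation}\label{eq:covariance}
\Psi^U(UAU^*;\mathbf U\bx)=\Psi(A;\bx).
\end{equation}
By Lemma \ref{lem:cutoff}(i), replacing $\mathbf U\bx$ by $\bx$ on the left costs $O(N^{C\epsilon}\sum_{a\in I}q_a)$ in expectation. It remains to compare $\E(\chi\Psi^U)(UAU^*)$ with $\E(\chi\Psi^U)(A)$. In both, replace the $O(N)$ entries in the rows and columns $I$ by Gaussians. Two moments match, so each replacement costs $O(N^{C\epsilon-3/2})$. The law of the new matrix is invariant under conjugation by $U$, so the two expectations have become equal.

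(ii) We have $\cD_{ab}=\sum_l\sum_{\omega\in\mathcal U}\re(\bar\omega A_{bl})\partial_{al}^\omega$. For $H=\partial_{al}^\omega(\chi\Psi)$, a Taylor expansion in $A_{bl}$ gives
\[
\E\re(\bar\omega A_{bl})H=(\beta N)^{-1}\E\partial_{bl}^\omega H+O(N^{C\epsilon-3/2}).
\]
Sum over $l$ and $\omega$.
\end{proof}

\section{Proof of Proposition \ref{prop:third}}
Fix $a\ne b$ and let $\Psi=(\partial_{ab}^\omega)^3\Phi$. Let $\check\nu$ be the law of $-x$, and put $\nu^s=\frac{1+s}2\nu+\frac{1-s}2\check\nu$. For $s,t\in[-1,1]$, let $\sqrt NA^{s,t}$ have independent entries with the following laws. The entries $(a,b)$ and $(b,a)$ have law $\nu^{st}$. The other off-diagonal entries have law $\nu^s$ in row and column $a$, and law $\nu^t$ in row and column $b$. All remaining entries have law $\nu$. Obtain $\bx^{s,t}$ from a test vector $\bx$ by multiplying its $\be_a,\bff_a$ components by $s$ and its $\be_b,\bff_b$ components by $t$. Set
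\[
g(s,t)=\E\,\chi(A^{s,t})\Psi(A^{s,t};\bx^{s,t}).
\]
For $s,t\in\{\pm1\}$ this operation is conjugation by a diagonal sign matrix, which multiplies $e_ae_b^*$ by $st$. By \eqref{eq:covariance}, $g(s,t)=st\,\E\Psi+O(N^{-D})$ at these four points. Hence
\[
4\,\E\Psi=\int_{-1}^1\int_{-1}^1\partial_s\partial_tg\dd s\dd t+O(N^{-D}).
\]
If $\partial_s$ acts on the test vectors, it gains a factor $q_a$ by Lemma \ref{lem:cutoff}(i). Otherwise it replaces the law of one of $O(N)$ entries by a bounded multiple of $\nu-\check\nu$. This measure annihilates polynomials of degree at most two, so a Taylor expansion in that entry gains $N^{-3/2}$. The sum over entries therefore gains $N^{-1/2}\le q_a$. In the same way $\partial_t$ gains $q_b$. The gains multiply, since all mixed derivatives of $\chi\Psi$ are bounded. The only exception is when $\partial_s$ and $\partial_t$ act on the same entry, $(a,b)$ or $(b,a)$, and these two terms gain $N^{-3/2}\le q_aq_b$. Thus $|\E\Psi|\lesssim N^{C\epsilon}q_aq_b$. Averaging over $a,b$ finishes the proof. \qed

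\section{Proof of Proposition \ref{prop:fourth}}
In this section $\approx$ means equality up to $O(N^{C\epsilon-1/2})$. Define
\[
\cD=\sum_a\cD_{aa},\qquad\cK=\frac1{\beta N^2}\sum_{a,b}\sum_{\omega\in\mathcal U}\cD_{ab}^\omega\cD_{ba}^{\bar\omega}.
\]
We prove in three steps that
\begin{equation}\label{eq:key}
\Av_{a,b}\E(\partial_{ab}^\omega)^4\Phi\approx3\,\E\big[N^{-2}\cD^2+2\cK-2N^{-1}\cD\big]\Phi .
\end{equation}

First we pass from one entry to a whole row. For distinct $a,b,l$, consider the real quartic form $p(y)=\E\partial_{e_ay^*}^4\Phi$ on $\F e_b+\F e_l$. The rotations of this space act transitively on its unit sphere. By Lemma \ref{lem:sym}(i), the form $p(y)-p(\bar\omega e_b)\|y\|^4$ is $O(N^{C\epsilon}(q_a+q_b+q_l))$ on that sphere, and hence so are its coefficients. Apply the Laplacian in $y_b$ and then the Laplacian in $y_l$. This sends $\|y\|^4$ to $8\beta^2$, and it sends $p$ to $24\sum_{\omega',\omega''\in\mathcal U}\E(\partial_{ab}^{\omega'})^2(\partial_{al}^{\omega''})^2\Phi$. Now average over $a,b,l$. Coinciding indices form a fraction $O(N^{-1})$ of all terms, so
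\begin{equation}\label{eq:step1}
\Av_{a,b}\E(\partial_{ab}^\omega)^4\Phi\approx3\Av_a\E\cL_{aa}^2\Phi .
\end{equation}

Next, $\cD_{aa}$ is the Euler operator of row $a$, and $\cL_{aa}$ is a multiple of the Laplacian of that row. Thus $\cD_{aa}\cL_{aa}=\cL_{aa}(\cD_{aa}-2)$. Two applications of Lemma \ref{lem:sym}(ii) give
\begin{equation}\label{eq:step2}
\E\cL_{aa}^2\Phi\approx\E\cD_{aa}\cL_{aa}\Phi=\E\cL_{aa}(\cD_{aa}-2)\Phi\approx\E(\cD_{aa}^2-2\cD_{aa})\Phi .
\end{equation}

Finally, a rotation by $\pi/4$ takes $e_ae_a^*-e_be_b^*$ to $e_ae_b^*+e_be_a^*$. By Lemma \ref{lem:sym}(i),
\begin{align*}
\Av_{a,b}\E(\cD_{aa}-\cD_{bb})^2\Phi&\approx\Av_{a,b}\E(\cD_{ab}+\cD_{ba})^2\Phi\\
&=\Av_{a,b}\E(\cD_{ab}-\cD_{ba})^2\Phi+4\Av_{a,b}\E\cD_{ab}\cD_{ba}\Phi .
\end{align*}
The first term of the last line is $\approx0$, by Lemma \ref{lem:sym}(ii) with $\Psi=(\cD_{ab}-\cD_{ba})\Phi$ and because $\cL_{ab}=\cL_{ba}$. In the second term we may replace $\cD_{ab}\cD_{ba}$ by $\cD_{ab}^\omega\cD_{ba}^{\bar\omega}$. This is Lemma \ref{lem:sym}(i) for the matrix $U$ that multiplies $e_a$ by $\omega$. Therefore
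\begin{equation}\label{eq:step3}
\Av_a\E\cD_{aa}^2\Phi\approx\E\big[N^{-2}\cD^2+2\cK\big]\Phi .
\end{equation}
Combining \eqref{eq:step1}--\eqref{eq:step3} gives \eqref{eq:key}. The proposition now follows from the next lemma.

\begin{lemma}\label{lem:contr}
We have $\E|N^{-1}\cD\Phi|+\E|N^{-2}\cD^2\Phi|+\E|\cK\Phi|\lesssim N^{C\epsilon-1/100}$.
\end{lemma}

\section{Contractions}\label{sec:contr}
Call a random variable \emph{bounded} if it is $\prec N^{C\epsilon}$, and \emph{small} if its $L^1$ norm is $O(N^{C\epsilon-1/100})$. All variables below have polynomially bounded moments, so the product of a small and a bounded one is small. We move the shift $\xi$ into the spectral parameters. Thus $z$ is a deterministic point of a window plus $\xi$, and all estimates are uniform in that point. Put
\[
\cA=\begin{pmatrix}0&A\\0&0\end{pmatrix}=\sum_a\be_a\br_a^*=zF+E_1\cH_z .
\]

\begin{lemma}\label{lem:orth}
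\textup{(i)} For $\zeta$ in the $j$-th window, $N^{-1}\tr\cA G_\zeta-(1-|z_j|^2)$ is small.

\textup{(ii)} Let each of $\fp,\fp'$ be a vector or matrix of one of the forms
\begin{equation}\label{eq:list}
\rho_j^{-1}N^{-1/2}G_\zeta\by,\qquad N^{-1}G_\zeta,\qquad N^{-1/2}T_{\zeta\zeta'}\be,\qquad N^{-1}T_{\zeta\zeta'},
\end{equation}
with $\zeta$ in the $j$-th window, $\by$ a deterministic unit vector and $\be$ a coordinate vector. The windows of $\fp$ and $\fp'$ may differ. Then $\|\fp\|_\HS$ is bounded, and the trace norm of $\fp^*\cA\fp'$ is small.

Both statements also hold with $\cA^*$ in place of $\cA$.
\end{lemma}
\begin{proof}
The last assertion follows by taking adjoints. Let $\eta_0=N^{-0.72}$, which exceeds every $\eta_j$, and set
\[
\Pi_z=\eta_0^2(\cH_z^2+\eta_0^2)^{-1},\qquad h(z)=\|\Pi_z^{1/2}F\Pi_z^{1/2}\|_\HS^2 .
\]
The matrix $\Pi_z$ is block diagonal, and $i\Pi_z/\eta_0$ is the block diagonal part of $G=G_{(z,\eta_0)}$. Hence
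\[
\partial_{\bar z}\tr FG=\tr FGF^*G=-\eta_0^{-2}h(z).
\]
The local law \eqref{eq:iso} gives
\begin{equation}\label{eq:FG}
N^{-1}\tr FG_{(z,\eta_0)}+\bar z_j\prec N^{-0.14}.
\end{equation}
Integrating by parts against the density of $\xi$, we get
\begin{equation}\label{eq:h}
\E h(z)\lesssim\eta_0^2\,N^{0.51}N^{0.87}=N^{-0.06}.
\end{equation}

(i) The block off-diagonal part of $G_\zeta$ is $\re G_\zeta=\cH_z(\cH_z^2+\eta^2)^{-1}$, and
\[
\re G_\zeta-\re G_{(z,\eta_0)}=(1-\eta^2/\eta_0^2)\,\Pi_z^{1/2}(\re G_\zeta)\Pi_z^{1/2}.
\]
So $N^{-1}|\tr F(G_\zeta-G_{(z,\eta_0)})|\le h(z)^{1/2}N^{-1}\|G_\zeta\|_\HS$. This is small by \eqref{eq:h} and Lemma \ref{lem:apriori}. Now use \eqref{eq:FG} and $\cA G_\zeta=E_1+i\eta E_1G_\zeta+zFG_\zeta$.

(ii) Boundedness is part of Lemma \ref{lem:apriori}. For any $z'$ put $s=|z-z'|/\eta_0$. Since $\|\cH_z-\cH_{z'}\|=s\eta_0$, we have $\Pi_{z'}\le(1+s)^2\Pi_z$, and so $\|\Pi_zF\Pi_{z'}\|\le(1+s)h(z)^{1/2}$. The identity $(z-z')F=E_1\cH_{z'}-\cH_zE_2$ gives $\|\Pi_zF\Pi_{z'}\|\le\min\{1,1/s\}$. Multiplying the two bounds, we obtain
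\begin{equation}\label{eq:PAP}
\|\Pi_z\cA\Pi_{z'}\|\lesssim h(z)^{1/4}+\eta_0,\qquad|z'|\le2 .
\end{equation}
The right side is small by \eqref{eq:h}.

We claim that $\|(1-\Pi_z)\fp\|_\HS$ is small when $\zeta=(z,\eta)$ is as in \eqref{eq:list}. By functional calculus, $G_\zeta^*(1-\Pi_z)^2G_\zeta\le\eta_0^{-1}\im G_{(z,\eta_0)}$. Use \eqref{eq:iso} for the first two forms of $\fp$, and \eqref{eq:mono} and \eqref{eq:J} for the fourth. This yields
\[
\E\|(1-\Pi_z)\fp\|_\HS^2\lesssim N^{C\epsilon}\,\frac{\rho_j+\eta_0^{1/3}}{N\rho_j^2\eta_0}\lesssim N^{C\epsilon-0.02},
\]
where we used $\rho_j\ge N^{-1/4}$. The third form reduces to the fourth. Indeed, the law of $A$ is invariant under conjugation by permutations, so $\E\|(1-\Pi_z)T_{\zeta\zeta'}\be\|^2\le N^{-1}\E\|(1-\Pi_z)T_{\zeta\zeta'}\|_\HS^2$.

Let $\Pi,\Pi'$ be the matrices associated in this way with $\fp,\fp'$. Insert
\[
\cA=\Pi\cA\Pi'+(1-\Pi)\cA\Pi'+\cA(1-\Pi')
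\]
into $\fp^*\cA\fp'$. Each term is small in trace norm, by \eqref{eq:PAP}, the claim, and $\|A\|\prec1$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:contr}}
By the chain rule it is enough to show, for any two observables $Y,Y'$, that
\begin{equation}\label{eq:four}
N^{-1}\cD Y,\qquad N^{-2}\cD^2Y,\qquad\cK Y,\qquad\frac1{\beta N^2}\sum_{a,b,\omega}(\cD_{ab}^\omega Y)(\cD_{ba}^{\bar\omega}Y')
\end{equation}
are small. Note that $N^{-1}\cD Y$ is also bounded, by Lemma \ref{lem:cutoff}(i).

We have $\cD\cH_z=\cD^2\cH_z=N\cK\cH_z=\cA+\cA^*$. So the terms of \eqref{eq:four} in which two derivatives fall on the same $\cH_z$ are bounded multiples of $N^{-1}\cD Y$. For the other terms put $V=\cD_{ab}^\omega\cH_z$ and $V'=\cD_{ba}^{\bar\omega}\cH_z$. For any matrices $X,S,S'$, expanding $V$ and $V'$ gives
\begin{align}
\frac1\beta\sum_{a,b,\omega}VXV'&=\sum_{\mathcal B\in\{\cA,\cA^*\}}\big[\tr(X\mathcal B)\,\mathcal B+\mathbf 1_{\beta=1}\,\mathcal BX^{\mathsf T}\mathcal B^*\big],\label{eq:c1}\\
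\frac1\beta\sum_{a,b,\omega}\tr(SV)\tr(S'V')&=\sum_{\mathcal B\in\{\cA,\cA^*\}}\tr\big[S\mathcal B(S'+\mathbf 1_{\beta=1}S'^{\mathsf T})\mathcal B\big].\label{eq:c2}
\end{align}
In the complex case the omitted terms carry a factor $\omega^{\pm2}$ and cancel. In the real case $G_{(z,\eta)}^{\mathsf T}=G_{(\bar z,\eta)}$. Transposition therefore only replaces windows, vectors and $\xi$ by their conjugates, and Lemma \ref{lem:orth} still applies.

Below, each $X_i$ is a matrix of type $G$ or $T$, and each $\mathcal B_i$ is $\cA$ or $\cA^*$. By \eqref{eq:rules}, the first variation of an observable is an integral of terms $\tr SV$, where $S=G_\zeta$ or $S=X_1\by\bx^*X_2$ and $\bx,\by$ are its test vectors. Its second variation is an integral of terms $\tr G_\zeta VG_\zeta V'$ or $\bx^*X_1VX_2V'X_3\by$, and of the same terms with $V,V'$ exchanged. Insert $\cD\cH_z=\cA+\cA^*$, \eqref{eq:c1} or \eqref{eq:c2}. Each expression in \eqref{eq:four} becomes a finite sum of integrals of products of one or two factors. Each factor is either a trace $N^{-1}\tr X_1\mathcal B_1$ or one of the chains
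\[
N^{-1}\bx^*X_1\mathcal B_1X_2\by,\qquad N^{-2}\bx^*X_1\mathcal B_1X_2\mathcal B_2X_3\by,\qquad N^{-2}\tr X_1\mathcal B_1X_2\mathcal B_2 .
\]

The traces are bounded, by \eqref{eq:row} and Lemma \ref{lem:apriori}. An observable of the second type has a prefactor $\rho_j^{-1}$, which we attach to its vector $G_\zeta\by$ or to the transpose of that vector. Up to a factor $O(1)$, each chain then has the form
\[
\fp_1^*\mathcal B_1\fp_2,\qquad\fp_1^*\mathcal B_1\fp_2\mathcal B_2\fp_3\qquad\text{or}\qquad\tr\fp_1^*\mathcal B_1\fp_2\mathcal B_2,
\]
with $\fp_i$ from \eqref{eq:list}. It is bounded and small by Lemma \ref{lem:orth}(ii). Hence every term that contains a chain is small.

Terms without a chain come only from observables of the first type. They have the form $\int(N^{-1}\tr G_\zeta\mathcal B_1)^k\dd\mu$ with $k\in\{1,2\}$. They are small by Lemma \ref{lem:orth}(i), because $\mu$ has mass zero. \qed

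\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Fix $\epsilon\le1/100$ for which Corollary \ref{cor:couple} holds, and set
\[
\kappa=\epsilon/100,\qquad c=\kappa/100,\qquad\ell=N^{-\kappa/20},\qquad\eta_j'=N^{-\kappa}\eta_j,\qquad\eta_j''=N^{-\epsilon}\eta_j .
\]
Near $z_j$ we use the coordinate $w=\sqrt N(z-z_j)$, and we write $\mathbb B_s=\{|w|\le R+s\}$. Small singular values $\sigma_k=\sigma_k(A-z)$ are detected by
\[
n_j(z)=L_{(z,2\eta_j')}-L_{(z,\eta_j')}\asymp\sum_k\frac{\eta_j'^2}{\sigma_k^2+\eta_j'^2}.
\]
We need the following properties of the Ginibre matrix. They are proved at the end of this section.

\begin{lemma}\label{lem:gin}
For each $j$, with probability $1-O(\ell)$, the matrix $\tilde A$ has these properties.
\begin{enumerate}
\item[(i)] We have $\int_{\mathbb B_4}n_j\dd^2w\le N^{-\kappa/4}$.
\item[(ii)] Its eigenvalues in $\mathbb B_4$ are $100\ell$-separated in the coordinate $w$.
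\item[(iii)] The unit eigenvectors $u,v$ of each such eigenvalue satisfy
\[
\sqrt N\rho_j|v^*u|,\ \sqrt N\|Q^*u\|,\ \sqrt N\|Q^*v\|\le N^\kappa,\qquad\sqrt N|e_1^*u|,\ \sqrt N|e_1^*v|\ge N^{-\kappa}.
\]
\end{enumerate}
\end{lemma}

\subsection{The coupling}
Fix a smooth $\psi:\C\to[0,1]$ that equals $1$ on $|w|\le1$ and is supported in $|w|<2$. For every $j$ and every grid point $\alpha\in\ell\mathbb Z[i]\cap\mathbb B_2$, let $\gamma_{j\alpha}$ be the circle $|w-\alpha|=5\ell$. Apply Corollary \ref{cor:couple}, with radius $R+3$, to the following observables.
\begin{enumerate}
\item[(a)] The integrals $\int_{\mathbb B_3}n_j\dd^2w$.
\item[(b)] The integrals $\frac1{4\pi}\int\Delta\phi(w)L_{(z,\eta_j')}\dd^2w$, for $\phi=\psi(\frac{w-\alpha}\ell)$ and $\phi=\psi(\frac{w-\alpha}{10\ell})$.
\item[(c)] The integrals $\rho_j^{-1}\oint_{\gamma_{j\alpha}}(0,x)^*G_{(z,\eta_j'')}(y,0)\dd w$, where $x,y$ range over $e_1$ and the columns of $Q$.
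\item[(d)] The integrals over $\gamma_{j\alpha}\times\gamma_{k\alpha'}$ of $\be_1^*T_{\zeta\zeta'}\be_1\dd\bar w\dd w'$ with $E=E_2$, and of $\bff_1^*T_{\zeta\zeta'}\bff_1\dd w\dd\bar w'$ with $E=E_1$. Here $\zeta=(z,\eta_j'')$ and $\zeta'=(z',\eta_k'')$.
\end{enumerate}
There are $O(m^2r^2\ell^{-4})\le N^\epsilon$ of them. By Theorem \ref{thm:comp} with $\kappa$ in place of $\epsilon$, we may assume that $A,\tilde A\in\cG(\kappa)$. We also assume that the coupling succeeds, that Lemma \ref{lem:gin} holds for all $j$, and that $\tilde A$ satisfies \eqref{eq:angles} with $\prec1$ replaced by $\le N^\kappa$. The excluded events have probability $O(m\ell)=o(N^{-c})$.

From now on we rename $A-\xi$ and $\tilde A-\tilde\xi$ as $A$ and $\tilde A$. This moves the eigenvalues by at most $N^{-0.01}\le\ell$ in the coordinate $w$.

\subsection{Matching the eigenvalues}
By (a), both matrices satisfy $\int_{\mathbb B_3}n_j\dd^2w\le2N^{-\kappa/4}$. Put
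\[
D_j(z)=L_{(z,\eta_j')}-L_{(z,0)}=\sum_k\log(1+\eta_j'^2/\sigma_k^2)\ge0 .
\]
Let $B$ be as in Proposition \ref{prop:lsv}(ii). Where $\sigma_1\ge N^{-B}$, we have $D_j\lesssim n_j\log N$. Writing $L_{(z,0)}$ as a sum over eigenvalues shows that $\E\int_{\mathbb B_3}D_j^2\dd^2w\lesssim N^3$. By Cauchy--Schwarz, the set where $\sigma_1<N^{-B}$ contributes $O(N^{-3})$ to $\E\int_{\mathbb B_3}D_j\dd^2w$. So, outside an event of probability $O(N^{-1})$, both matrices satisfy
\begin{equation}\label{eq:D}
\int_{\mathbb B_3}D_j\dd^2w\le N^{-\kappa/5}=\ell^4\qquad\text{for all }j .
\end{equation}

Girko's formula states that the sum of $\phi$ over the eigenvalues is $\frac1{4\pi}\int\Delta\phi\,L_{(z,0)}\dd^2w$. By (b) and \eqref{eq:D}, these sums for $A$ and $\tilde A$ differ by $O(\ell^2)<\frac12$. Suppose that one matrix has an eigenvalue in $\mathbb B_1$, and choose $\alpha$ within $\ell$ of it. The first choice of $\phi$ shows that the other matrix has an eigenvalue within $2\ell$ of $\alpha$. The second choice and Lemma \ref{lem:gin}(ii) show that each matrix has at most one eigenvalue within $10\ell$ of $\alpha$, counted with multiplicity. We pair these two eigenvalues. Each is the only eigenvalue of its matrix within $3\ell$ of the other. So the pairing does not depend on $j$ or $\alpha$, and it defines a bijection $\Lambda\to\tilde\Lambda$. The eigenvalue part of \eqref{eq:main1} is $O(\ell)$. We fix one choice of $(j,\alpha)$ for each pair.

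The circle $\gamma_{j\alpha}$ is at distance at least $3\ell$ from both spectra. Off the spectrum, the function $\log(1+\eta_j'^2\|(A-z)^{-1}\|^2)$ is subharmonic and at most $D_j$. The mean value inequality on discs of radius $\ell$ and \eqref{eq:D} show that it is $O(\ell^2)$ on the circle. Hence, for both matrices,
\begin{equation}\label{eq:gap}
\sigma_1(A-z)\ge\eta_j'\qquad\text{on }\gamma_{j\alpha}.
\end{equation}

\subsection{Matching the eigenvectors}
We first remove the regularization from (c) and (d). On one of the chosen circles, write $G,G',G''$ for the resolvents at $\eta=0,\eta_j',\eta_j''$. Since $A\in\cG(\kappa)$ and $2i\im G'=G_{(z,\eta_j')}-G_{(z,-\eta_j')}$, we have $\|G'\bx\|^2\le N^{5\kappa}\rho_j/\eta_j'$ for $\bx\in\cV$. By \eqref{eq:gap}, the same bound holds for $G$ and $G''$ up to a factor $2$. The identity $G-G''=-i\eta_j''GG''$ then gives
\[
\rho_j^{-1}|\bx^*(G-G'')\by|\lesssim N^{6\kappa-\epsilon}.
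\]
For a coordinate vector $\be$, write $G\be=G'\by_0$ and $G''\be=G'\by_1$. Then
\[
\by_0=\be-i\eta_j'G\be,\qquad\by_0-\by_1=-i\eta_j''(\cH_z-i\eta_j')GG''\be .
\]
From $\|\cdot\|_1\le\sqrt{2N}\|\cdot\|$ we get $\|\by_0\|_1\lesssim N^{2\kappa}$ and $\|\by_0-\by_1\|_1\lesssim N^{3\kappa-\epsilon}$. The same applies to the adjoint resolvents. The entries of $T$ at heights $(\eta_j',\eta_k')$ are $O(N^{5\kappa})$. Therefore its entries at heights $(0,0)$ and $(\eta_j'',\eta_k'')$ differ by $O(N^{10\kappa-\epsilon})$. So we may set $\eta=0$ in (c) and (d) at a cost $O(N^{10\kappa-\epsilon})$.

The lower left block of $G$ is $(A-z)^{-1}$, and
\[
\sqrt NP_\lambda=-\frac1{2\pi i}\oint_{\gamma_{j\alpha}}(A-z)^{-1}\dd w .
\]
Put $\bp_\lambda=P_\lambda e_1/\rho_j$ and $\bq_\lambda=P_\lambda^*e_1/\rho_j$, and let $\mu\in\Lambda$ belong to the $k$-th window. Since $P_\lambda^2=P_\lambda$, the observables (c) and (d) show that each of
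\[
\sqrt NQ^*\bp_\lambda,\quad\sqrt NQ^*\bq_\lambda,\quad\sqrt N\rho_j\,\bq_\lambda^*\bp_\lambda,\quad\sqrt Nd_{jk}\,\bp_\lambda^*\bp_\mu,\quad\sqrt Nd_{jk}\,\bq_\lambda^*\bq_\mu
\]
differs from its counterpart for $\tilde A$ by at most $N^{-\epsilon/2}$. The case $\mu=\lambda$ covers $\|\bp_\lambda\|^2$ and $\|\bq_\lambda\|^2$. By Lemma \ref{lem:gin}(iii),
\[
\|\tilde\bp_\lambda\|,\ \|\tilde\bq_\lambda\|\ge N^{-2\kappa},\qquad\sqrt N\rho_j|\tilde\bq_\lambda^*\tilde\bp_\lambda|\ge N^{-3\kappa}.
\]
So $\|\bp_\lambda\|$, $\|\bq_\lambda\|$ and $\bq_\lambda^*\bp_\lambda$ agree with their counterparts up to factors $1+O(N^{-\epsilon/3})$. Choose $u_\lambda=\bp_\lambda/\|\bp_\lambda\|$ and $v_\lambda=\bq_\lambda/\|\bq_\lambda\|$, and likewise for $\tilde A$. Now use the upper bounds of Lemma \ref{lem:gin}(iii), the bound \eqref{eq:angles} for $\tilde A$, and $1+\sqrt N|\lambda-\mu|\asymp\sqrt Nd_{jk}$. They show that all eigenvector terms in \eqref{eq:main1}--\eqref{eq:main3} are $O(N^{\kappa-\epsilon/3})$. This proves Theorem \ref{thm:main}. \qed

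\subsection{Proof of Lemma \ref{lem:gin}}
(i) The local law gives $\sum_k\eta_j^2/(\sigma_k^2+\eta_j^2)\prec1$, so $n_j\prec1$. If $\sigma_1\ge N^{-\kappa/2}\eta_j$, the same bound gives $n_j\prec N^{-\kappa}$. The complementary event has probability $O(N^{-\kappa/2})$ by Proposition \ref{prop:lsv}(i). Thus $\E n_j\lesssim N^{-0.4\kappa}$, and Markov's inequality applies.

(ii) We work with the eigenvalues of $\sqrt N\tilde A$. In the complex case their two-point function is at most $\pi^{-2}$, and the claim follows. In the real case, let $\mathbb S$ be the union of the disc and its mirror image, and let $\mathbb S'$ be the unit neighborhood of $\mathbb S$. Remove from the spectrum either two real eigenvalues or one conjugate pair. Let $\mathsf p$ be the monic polynomial whose roots are the remaining eigenvalues, and put $\varphi(s)=|\mathsf p(s)|e^{-|s|^2/2}$. By \eqref{eq:density}, the joint intensities of $\mathsf p$ and the removed pair are comparable to
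\[
|s-s'|\varphi(s)\varphi(s')\dd s\dd s'\,\mathfrak m(\mathrm d\mathsf p)\qquad\text{and}\qquad\min\{|\im s|,1\}\varphi(s)^2\dd^2s\,\mathfrak m(\mathrm d\mathsf p)
\]
respectively, with the same measure $\mathfrak m$. For each $s_0$, the function $\varphi(s)^{1/2}e^{|s-s_0|^2/4}$ is subharmonic. The mean value inequality, H\"older's inequality and the local integrability of $|\im s|^{-1/3}$ give
\[
\sup_{\mathbb S}\varphi^2\lesssim\Big(\int_{\mathbb S'}\varphi^{1/2}\dd^2s\Big)^4\lesssim\int_{\mathbb S'}\min\{|\im s|,1\}\varphi^2\dd^2s .
\]
If (ii) fails, then either two real eigenvalues in $\mathbb S$ are $100\ell$-close, or a nonreal $s\in\mathbb S$ is $100\ell$-close to $\bar s$ or to a root of $\mathsf p$. For fixed $\mathsf p$, these positions have total intensity at most $O(\ell^2)(1+\#\{\text{roots of }\mathsf p\text{ in }\mathbb S'\})\sup_{\mathbb S}\varphi^2$. Integrate over $\mathsf p$ and use the last display. The probability of failure is $O(\ell^2\,\E[\mathcal N(1+\mathcal N)])$, where $\mathcal N\prec1$ counts the eigenvalues in $\mathbb S'$.

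(iii) There are $\prec1$ eigenvalues to consider. The bounds involving $Q$ and $e_1$ follow on conjugating $\tilde A$ by an independent Haar matrix. For the remaining bound we first show that $\sigma_3(\tilde A-z)\prec\eta_j$, uniformly in the disc. Fix a small $\tau>0$, and let $\mathsf m(\eta)=N^{-1}\sum_k\eta/(\sigma_k^2+\eta^2)$. By \eqref{eq:iso}, with overwhelming probability $\mathsf m(\eta)\asymp\rho_j+\eta^{1/3}$ for $N^\tau\eta_j\le\eta\le1$. Take $\eta=N^\tau\eta_j$. If $\sigma_3\ge N^\tau\eta$, then
\[
\mathsf m(\eta)\le\frac2{N\eta}+2N^{-\tau}\mathsf m(N^\tau\eta)\lesssim N^{-2\tau/3}\mathsf m(\eta),
\]
which is impossible.

Now put a given eigenvalue $\lambda$ first in the Schur form $\big(\begin{smallmatrix}A_0&W\\0&A_1\end{smallmatrix}\big)$, where $A_0$ has size at most two. Let $v_0$ be the unit left eigenvector of $A_0$. The left eigenvector of the whole matrix is proportional to the row $(v_0^*,-v_0^*W(A_1-\lambda)^{-1})$. Let $y$ be the unit right singular vector of $A_1-\lambda$ for its least singular value. By interlacing,
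\[
|v^*u|\le\frac{\sigma_1(A_1-\lambda)}{|v_0^*Wy|}\le\frac{\sigma_3(\tilde A-\lambda)}{|v_0^*Wy|}.
\]
Given $A_0$ and $A_1$, the variable $v_0^*Wy$ is a centered Gaussian with second absolute moment $N^{-1}$. Its modulus exceeds $N^{-1/2-\kappa/2}$ with probability $1-O(N^{-\kappa/2})$. This proves (iii). \qed

\subsection{Proof of Corollaries \ref{cor:explicit} and \ref{cor:indep}}
By Proposition \ref{prop:local}(iii), each sum has $\prec1$ nonzero terms. Theorem \ref{thm:main} therefore lets us replace $A$ by $\tilde A$ at a cost $O(N^{-c/2})$.

For Corollary \ref{cor:explicit}, order the Schur form so that $\lambda_1,\dots,\lambda_{m_R}$ come first and $\lambda_{m_R+1},\dots,\lambda_m$ come last. The required right eigenvectors involve only the leading block, and the left ones only the trailing block. Given the eigenvalues, $(y_j)_j$ thus has the law of $(U'x_j)_j$ up to phases, where $U'$ consists of $m$ columns of an independent Haar unitary. By Gram--Schmidt, $\sqrt NQ^*U'$ can be coupled with $\Gamma$ at $L^1$ distance $O(N^{-1/2})$. Integrating against the determinantal correlation function gives the formula.

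For Corollary \ref{cor:indep}, note that $v_\lambda^*u_\mu=0$ for $\lambda\ne\mu$. By Lemma \ref{lem:gin}(iii), also $|v_\lambda^*u_\lambda|\le N^{\kappa-1/4}$ outside an event of probability $O(\ell)$. In the complex case the Schur form bounds each of $|u_\lambda^*u_\mu|$ and $|v_\lambda^*v_\mu|$ by $|g|/(\sqrt N|\lambda-\mu|)$, where $g$ is a standard Gaussian given the spectrum. The Gram matrix of the $2m$ eigenvectors thus tends to the identity in probability, and the expected number of tuples is $O(1)$. Conjugation by an independent Haar unitary gives the claim.

In the real case, \eqref{eq:angles} shows that the $2m$ eigenvectors and their conjugates are orthonormal up to a negative power of $N$. The same then holds for their $4m$ real and imaginary parts, multiplied by $\sqrt2$. Conjugation by an independent Haar orthogonal matrix finishes the proof. \qed

\section{Green's function estimates}\label{sec:green}
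We state here the results quoted from the literature, and then deduce the a priori bounds. For $\eta>0$, let $\varrho=\varrho(z,\eta)>0$ and $M_\zeta$ be given by
\[
\frac1\varrho=\eta+\varrho+\frac{|z|^2}{\eta+\varrho},\qquad M_\zeta=i\varrho-\frac{\varrho}{\eta+\varrho}(zF+\bar zF^*).
\]
Let $|z-z_j|,|z'-z_k|\lesssim N^{-1/2}$, $\eta\in[\eta_j,1]$ and $\eta'\in[\eta_k,1]$. In this range the cubic equation gives $\varrho\asymp\rho_j+\eta^{1/3}$. Write $\varrho'=\varrho(z',\eta')$.

\begin{prop}\label{prop:local}
Suppose that $\nu$ has all moments. The following hold in the real and in the complex case.
\begin{enumerate}
\item[(i)] For deterministic unit vectors $\bx,\by$ \textup{(\cite{AEK21,CESreal}; see \cite[Section 3.1]{CEX})},
\begin{equation}\label{eq:iso}
\bx^*(G_\zeta-M_\zeta)\by\prec\sqrt{\varrho/(N\eta)} .
\end{equation}
\item[(ii)] The two-resolvent local laws of \textup{\cite[Sections 3.2--3.3]{CEX}} give
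\begin{equation}\label{eq:two}
N^{-1}\tr\im G_\zeta\im G_{\zeta'}\prec\varrho\varrho'/|z-z'|^2 .
\end{equation}
By \textup{\cite[Theorem 2.2]{CEX}}, simultaneously for all eigenvalues,
\begin{equation}\label{eq:angles}
(1+\sqrt N|\lambda-\mu|)(|u_\lambda^*u_\mu|+|v_\lambda^*v_\mu|)\prec1 .
\end{equation}
\item[(iii)] We have $\|A\|\prec1$. By the local circular law \textup{\cite[Theorem 2.3 and the remarks after it]{AEK21}}, a disc of radius $O(N^{-1/2})$ contains $\prec1$ eigenvalues.
\end{enumerate}
\end{prop}

The constants in (i), (ii) and in the norm bound depend on $\nu$ only through its moments. By a net argument, \eqref{eq:iso} and \eqref{eq:two} hold simultaneously for all spectral parameters. Local laws are often stated for $\eta\ge N^\tau\eta_j$ with arbitrary $\tau>0$. They extend to $\eta\ge\eta_j$ because $\partial_\eta G_\zeta=iG_\zeta^2$ and
\begin{equation}\label{eq:mono}
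G_{(z,s)}^*G_{(z,s)}\le(t/s)^2\,G_{(z,t)}^*G_{(z,t)}=(t/s^2)\im G_{(z,t)},\qquad0<|s|\le t .
\end{equation}

\begin{prop}\label{prop:lsv}
Let $|z-z_j|\lesssim N^{-1/2}$.
\begin{enumerate}
\item[(i)] For $0<t\le1$ we have $\pp(\sigma_1(\tilde A-z)\le t\eta_j)\lesssim t$ \textup{\cite[Corollary 2.4]{CESlsv}}.
\item[(ii)] Under \eqref{eq:assumption} there is $B$ such that $\pp(\sigma_1(A-z)\le N^{-B})\lesssim N^{-10}$ \textup{\cite[Theorem 2.1]{TV08}}.
\end{enumerate}
\end{prop}

We also used classical facts about $\tilde A$; see \cite{Ede97,BD20}. It has a Schur form $\tilde A=USU^*$ whose diagonal blocks may be placed in any order determined by the spectrum. The blocks have size one, except for one block of size two for each conjugate pair in the real case. The entries above the blocks are Ginibre entries, $U$ is Haar, and the blocks, these entries and $U$ are independent. In the complex case the eigenvalues of $\sqrt N\tilde A$ are determinantal with kernel $K_N$. In the real case, on unordered configurations with $l$ conjugate pairs, they have density
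\begin{equation}\label{eq:density}
C_N\,2^l\prod_{a<b}|s_a-s_b|\prod_{a=1}^N|e^{-s_a^2/2}|\operatorname{erfc}(\sqrt2|\im s_a|)^{1/2},
\end{equation}
where $C_N$ does not depend on $l$.

\begin{lemma}\label{lem:apriori}
Suppose that $\nu$ has all moments. Uniformly over the windows, the basic quantities \eqref{eq:basic} are $\prec N^{4\epsilon}$. Moreover, $\|G_\zeta\by\|\prec N^{1/2+\epsilon}\rho_j$ for $\zeta\in\cW_j$ and any deterministic unit vector $\by$.
\end{lemma}
\begin{proof}
At $\eta=\eta_j$, the local law gives $\bx^*(G_\zeta+z_jF+\bar z_jF^*)\by\prec\rho_j$. By \eqref{eq:mono}, $\|G_{(z,s)}\by\|^2\prec\rho_j\eta_j/s^2$ for $|s|\le\eta_j$. This is the last claim. Integrating $\partial_sG=iG^2$, and taking adjoints for $\eta<0$, we get
\[
\bx^*(G_\zeta+z_jF+\bar z_jF^*)\by\prec N^\epsilon\rho_j,\qquad\zeta\in\cW_j .
\]
This bounds the first two basic quantities.

For the third, put $\Theta=\sqrt N\rho_j\rho_k/d_{jk}\ge\frac13$. For $s,s'>0$, let $G=G_{(z,s)}$, $G'=G_{(z',s')}$ and $J=N^{-1}\tr\im G\im G'$. Since $\im G$ and $\im G'$ are block diagonal, for $E,E'\in\{E_1,E_2\}$ we have
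\begin{equation}\label{eq:HS}
\|GEG'\|_\HS^2\le\frac{NJ}{ss'},\qquad|\partial_s\partial_{s'}\tr GEG'E'|=|\tr(GEG')(G'E'G)|\le\frac{NJ}{ss'}.
\end{equation}
These bounds persist if $G$ or $G'$ is replaced by its adjoint. For $s\in[\eta_j,1]$ and $s'\in[\eta_k,1]$, bounding one factor in norm gives
\[
J\prec\min\{\varrho/s',\varrho'/s\}\le(\varrho\varrho'/ss')^{1/2}\lesssim N\varrho\varrho' .
\]
Together with \eqref{eq:two}, this yields
\begin{equation}\label{eq:J}
J\prec\varrho\varrho'/d_{jk}^2 .
\end{equation}
Take the geometric mean of \eqref{eq:J} and $J\prec(\varrho\varrho'/ss')^{1/2}$. Since $\varrho^3/s\lesssim N\rho_j^4$ and $\varrho'^3/s'\lesssim N\rho_k^4$, we get $J\prec\Theta$. If instead one of $s\ge\eta_j$, $s'\ge\eta_k$ exceeds $1$, then $J\prec(1+s)^{-1}(1+s')^{-1}$. Use the first bound in \eqref{eq:HS} at $(\eta_j,\eta_k)$ with \eqref{eq:J}, integrate the second from infinity, and apply \eqref{eq:mono} below $\eta_j$ and $\eta_k$. For $X=G_\zeta EG_{\zeta'}$ with $\zeta\in\cW_j$ and $\zeta'\in\cW_k$, we obtain
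\begin{equation}\label{eq:X}
\|X\|_\HS+|\tr XE_1|+|\tr XE_2|\prec N^{1+2\epsilon}\Theta .
\end{equation}

It remains to pass to entries. Fix $a\ne b$, and let $I$ index the coordinates $\be_a,\be_b,\bff_a,\bff_b$. Let $X^{(I)}$ be the analogue of $X$ for the matrix $A$ with rows and columns $a,b$ removed. After rescaling by $1+O(N^{-1})$ this minor is again an i.i.d.\ matrix, so $X^{(I)}$ satisfies \eqref{eq:X}. Let $\mathbf h$ be the $I^c\times I$ block of $\cH_z$. The Schur complement formula gives
\[
X_{II}=(G_\zeta)_{II}\big[E_{II}+\mathbf h^*X^{(I)}\mathbf h\big](G_{\zeta'})_{II}.
\]
The four columns of $\mathbf h$ are independent of each other and of $X^{(I)}$. Each is supported in one summand, where it has i.i.d.\ centered entries of variance $N^{-1}$. The standard large deviation bound for quadratic forms and \eqref{eq:X} give $\|\mathbf h^*X^{(I)}\mathbf h\|\prec N^{2\epsilon}\Theta$. Hence $\|X_{II}\|\prec N^{4\epsilon}\Theta$. Since $T_{\zeta\zeta'}=X/\Theta$, the proof is complete.
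\end{proof}

\begin{thebibliography}{99}
\bibitem{AEK21} J.~Alt, L.~Erd\H{o}s, and T.~Kr\"uger. Spectral radius of random matrices with independent entries. \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{BZ18} F.~Benaych-Georges and O.~Zeitouni. Eigenvectors of non normal random matrices. arXiv:1806.06806.
\bibitem{BD20} P.~Bourgade and G.~Dubach. The distribution of overlaps between eigenvectors of Ginibre matrices. \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{BH26} P.~Bourgade and J.~Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BY17} P.~Bourgade and H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. \emph{Comm. Math. Phys.} 350 (2017).
\bibitem{CM98} J.~T. Chalker and B.~Mehlig. Eigenvector statistics in non-Hermitian random matrix ensembles. \emph{Phys. Rev. Lett.} 81 (1998).
\bibitem{CESlsv} G.~Cipolloni, L.~Erd\H{o}s, and D.~Schr\"oder. Optimal lower bound on the least singular value of the shifted Ginibre ensemble. \emph{Probab. Math. Phys.} 1 (2020).
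\bibitem{CESedge} G.~Cipolloni, L.~Erd\H{o}s, and D.~Schr\"oder. Edge universality for non-Hermitian random matrices. \emph{Probab. Theory Related Fields} 179 (2021).
\bibitem{CESreal} G.~Cipolloni, L.~Erd\H{o}s, and D.~Schr\"oder. Fluctuation around the circular law for random matrices with real entries. \emph{Electron. J. Probab.} 26 (2021).
\bibitem{CEX} G.~Cipolloni, L.~Erd\H{o}s, and Y.~Xu. Optimal decay of eigenvector overlap for non-Hermitian random matrices. arXiv:2411.16572.
\bibitem{DY} S.~Dubova and K.~Yang. Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d.\ entries. arXiv:2402.10197.
\bibitem{DYYY} S.~Dubova, K.~Yang, H.-T. Yau, and J.~Yin. Gaussian statistics for left and right eigenvectors of complex non-Hermitian matrices. arXiv:2403.19644.
\bibitem{Ede97} A.~Edelman. The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law. \emph{J. Multivariate Anal.} 60 (1997).
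\bibitem{HY26} J.~Huang and H.-T. Yau. Lecture notes on edge universality for random regular graphs. arXiv:2602.00975.
\bibitem{KY13} A.~Knowles and J.~Yin. Eigenvector distribution of Wigner matrices. \emph{Probab. Theory Related Fields} 155 (2013).
\bibitem{KY17} A.~Knowles and J.~Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{MO} A.~Maltsev and M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. arXiv:2310.11429.
\bibitem{MY22} J.~Marcinek and H.-T. Yau. High dimensional normality of noisy eigenvectors. \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{Oreal} M.~Osman. Bulk universality for real matrices with independent and identically distributed entries. arXiv:2402.04071.
\bibitem{Ovec} M.~Osman. Least non-zero singular value and the distribution of eigenvectors of non-Hermitian random matrices. arXiv:2404.01149.
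\bibitem{Oover} M.~Osman. Universality for diagonal eigenvector overlaps of non-Hermitian random matrices. arXiv:2409.16144.
\bibitem{Osparse} M.~Osman. Bulk universality for sparse complex non-Hermitian random matrices. arXiv:2508.03631.
\bibitem{TV08} T.~Tao and V.~Vu. Random matrices: the circular law. \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{TV15} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43 (2015).
\end{thebibliography}
\end{document}
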